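\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[A Kurosh type theorem for hyperbolic manifolds]{A Kurosh type theorem and finite generation for the factors of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\hh}{{\mathcal H}}
\newcommand{\hk}{{\mathcal K}}
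\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\begin{abstract}
Let $\G$ be the fundamental group of a closed hyperbolic manifold of dimension $d$. The factor $L\G$ is solid and has the Haagerup property. We show that it nevertheless has two forms of rigidity known from property (T). For $d\geq4$, free products of such factors satisfy a Kurosh type theorem, so that the factor of a connected sum determines the number of summands and their factors. For $d\geq6$, a von Neumann subalgebra which almost contains the generators of $\G$ almost contains the whole unit ball of $L\G$. In particular, $L\G$ is not an increasing union of proper irreducible subfactors. Both results hold for classes of groups defined by vanishing of cohomology.
\end{abstract}
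\maketitle

\section{Introduction}
The study of free product decompositions of type $\mathrm{II}_1$ factors began with Ozawa's theorem \cite{kurosh} that a free product of semiexact non-prime non-injective factors remembers its components. Ioana, Peterson and Popa \cite{ipp} proved the same for components having a regular diffuse subalgebra with the relative property (T). These results were unified and extended by Peterson \cite{peterson}, Chifan and Houdayer \cite{chh}, and Houdayer and Ueda \cite{hu}. In the examples to which they apply, a component is held in place by commutation, by normalizers, or by property (T). On the other hand, the free group factors have recently been shown to be mutually isomorphic \cite{openai}. Thus the free part of a decomposition is forgotten, and it is natural to ask what is remembered of a free product of one-ended hyperbolic groups. The basic test case is the group $\G$ of a closed hyperbolic manifold. Its factor is full and solid \cite{solid} and has the Haagerup property, so none of the above sources of rigidity is available. In dimension at least three, $L\G$ is known to be strongly $1$-bounded (see \cite{shl}), and hence it is not itself a free product of type $\mathrm{II}_1$ factors. This does not tell where a copy of $L\G$ sits inside a free product.

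In this paper, we obtain rigidity from a spectral gap on $1$-forms. Our first main result (Theorem \ref{thm:frp} and Corollary \ref{cor:kurosh}) is a Kurosh type theorem. It implies, for instance, that if $X_i$ and $Y_j$ are closed hyperbolic manifolds of dimension $d\geq4$ and
\[
L\pi_1(X_1\#\cdots\#X_n)\cong L\pi_1(Y_1\#\cdots\#Y_m),
\]
then $n=m$ and $L\pi_1(X_i)\cong L\pi_1(Y_i)$ after reordering. The method also shows that the spectral gap is an invariant of the factor, and that $L\G$ and $L\F_\infty$ have non-isomorphic ultrapowers. The former should be compared with Shlyakhtenko's theorem \cite{shl} that vanishing of the first $\ell_2$-Betti number is an invariant of the factor among finitely presented sofic groups, but not among finitely generated ones. In our statement the second group is arbitrary.

Our second main result (Theorem \ref{thm:sub}) is a von Neumann algebraic form of finite generation. If $d\geq6$ and $S$ is a finite generating set of $\G$, then there is a constant $C$ such that
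\[
\sup_{u\in\U(L\G)}\|u-E_{\NN}(u)\|_2\le C\max_{s\in S}\|s-E_{\NN}(s)\|_2
\]
for \emph{every} von Neumann subalgebra $\NN\subset L\G$. It follows that any increasing sequence of irreducible subfactors which generates $L\G$ is eventually constant. For factors with property (T), this phenomenon goes back to Connes and Jones \cite{cj} and Popa \cite{corr}. We do not know of an earlier example with the Haagerup property. The corresponding question for equivalence relations was studied by Gaboriau and Tucker-Drob \cite{gtd}. Finite generation of the group is not enough, since $L\F_2\cong L\F_\infty$.

\begin{defn}
A unitary representation $\pi$ of a discrete group is \emph{tempered}, or \emph{$2$-tempered}, if it is weakly contained in the regular representation. It is \emph{$4$-tempered} if $\pi\otimes\bar\pi$ is tempered. For $p\in\{2,4\}$, we denote by $\TT_p$ the class of finitely generated non-amenable groups $\G$ such that
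\begin{enumerate}
\item $\G$ has the rapid decay property,
\item the centralizer of every non-trivial element is amenable,
\item $H^1(\G,\pi)=0$ for every $p$-tempered representation $\pi$.
\end{enumerate}
\end{defn}

These groups are ICC, and $\TT_4\subset\TT_2$. The first two conditions hold for every torsion-free word hyperbolic group \cite{harpe}\cite{jolissaint}. The group of a closed hyperbolic $d$-manifold is in $\TT_p$ when $d-1>p$, and so are the groups of sufficiently pinched manifolds (Proposition \ref{prp:pinch}).

The proofs follow the pattern of Weil's local rigidity \cite{weil}. The difficulty is that a perturbation which is small in the $2$-norm cannot be linearized, because it may be of size one on a projection of small trace. We treat this part of the perturbation separately, and show that its small support already forces the required decay of matrix coefficients.

\section{Conventions and Preliminary Background}\label{sec:pre}
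A group $\G$ comes with a finite symmetric generating set $S$, and $B_R$ is the ball of radius $R$ in it. We regard $\G$ as a subgroup of $\U(L\G)$. Every finite von Neumann algebra comes with a faithful normal tracial state $\tau$, and inclusions are unital and trace preserving. We do not assume separability. Vectors in an $L^2$-space are identified with affiliated operators. We fix a free ultrafilter $\omega$ on $\N$, and limits in $n$ are taken along $\omega$. An ultraproduct of tempered representations is tempered. A $p$-tempered representation of a non-amenable group has no almost invariant vectors and contains no character.

For a unitary representation $\pi$ of $\G$ on $\hh$, let $\hh^{(p)}$ be the closed linear span of the vectors $\xi$ for which $\sum_{g\in B_R}|\ip{\pi(g)\xi,\xi}|^p$ grows at most polynomially in $R$. The set of such vectors is $\G$-invariant. The following is a variant of the argument of Cowling, Haagerup and Howe \cite{cowling}.

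\begin{lem}\label{lem:rd}
Let $p\in\{2,4\}$. The representation on $\hh^{(p)}$ is $p$-tempered. Conversely, if $\G$ has the rapid decay property, then there is a polynomial $P$ such that
\[
\sum_{g\in B_R}|\ip{\pi(g)\xi,\eta}|^p\le P(R)\|\xi\|^p\|\eta\|^p
\]
for every $p$-tempered $\pi$ and all vectors $\xi,\eta$.
\end{lem}
\begin{proof}
Let $p=2$, let $\xi$ be one of the vectors defining $\hh^{(2)}$, and let $f\in\C\G$. Since $(f^*f)^k$ is supported in a ball of radius $O(k)$, there is a polynomial $Q$ such that
\[
\ip{\pi(f^*f)^k\xi,\xi}\le Q(k)\|(f^*f)^k\|_2\le Q(k)\|\lambda(f)\|^{2k}.
\]
Hence $\xi$ is in the spectral subspace of $\pi(f^*f)$ for $[0,\|\lambda(f)\|^2]$, and so is all of $\hh^{(2)}$. For $p=4$, apply this to the vectors $\xi\otimes\bar\xi'$, using the Cauchy--Schwarz inequality. Rapid decay says that $\|\lambda(f)\|^2\le P(R)\|f\|_2^2$ for $f$ supported in $B_R$. The last assertion is the dual form of this inequality, applied to $\pi$ or to $\pi\otimes\bar\pi$.
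\end{proof}

If $\xi$ is a vector in a normal left $\MM$-module, its \emph{modulus} is the positive element $r\in L^2\MM$ such that $\ip{a\xi,\xi}=\tau(ar^2)$ for $a\in\MM$. We need two standard forms of the Cauchy--Schwarz inequality.

\begin{lem}\label{lem:cs}
For $a,b\in L^2\MM$, one has $|\tau(b^*a)|^2\le\tau(|a||b|)\,\tau(|a^*||b^*|)$. For vectors $\xi,\xi'$ in a normal left $\MM$-module with moduli $r,r'$, one has $|\ip{\xi,\xi'}|^2\le\|\xi\|\|\xi'\|\,\tau(rr')$.
\end{lem}
\begin{proof}
Write $a=|a^*|^{1/2}u|a|^{1/2}$ and $b=|b^*|^{1/2}v|b|^{1/2}$ with partial isometries $u,v$. Then
\[
|\tau(b^*a)|\le\bigl\||b^*|^{1/2}|a^*|^{1/2}\bigr\|_2\,\bigl\||a|^{1/2}|b|^{1/2}\bigr\|_2,
\]
which is the first inequality. The maps $ar\mapsto a\xi$ and $ar'\mapsto a\xi'$ extend to left $\MM$-linear partial isometries defined on $L^2\MM$. Hence $\ip{\xi,\xi'}=\tau(r'rc)$ for some contraction $c\in\MM$. By H\"older's inequality, $\|r'r\|_1\le\|r'^{1/2}\|_4\|r'^{1/2}r^{1/2}\|_2\|r^{1/2}\|_4$, which gives the second.
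\end{proof}

We say that a homomorphism $x\colon\G\to\U(\MM)$ is \emph{tempered} if the representation $\Ad x$ on $L^2\MM\ominus\C1$ is tempered. An inclusion $L\G\subset\MM$ is tempered if its restriction to $\G$ is. Such an inclusion has trivial relative commutant. If $\G\in\TT_p$, then $L\G\subset L\G$ is tempered, because the conjugation action on $\G\setminus\{1\}$ has amenable stabilizers. If $L\G\subset\MM$ is tempered and $L^2\tilde\MM\ominus L^2\MM$ is weakly contained in the coarse $\MM$-bimodule, then $L\G\subset\tilde\MM$ is tempered too. Indeed, conjugation on $L^2\MM\otimes L^2\MM$ is a multiple of the regular representation. In particular, $L\G\subset L\G\ast\NN$ is tempered for every $\NN$.

We recall the deformation of Ioana, Peterson and Popa. For $\MM=\MM_1\ast_{\A}\MM_2$, let $\tilde\MM=\MM\ast_{\A}(\A\bar\otimes L\F_2)$ and let $h_1,h_2$ be the principal arguments of the two generators of $\F_2$. The automorphism $\theta_t$ of $\tilde\MM$ is $\Ad e^{ith_j}$ on $\MM_j$ and the identity on $L\F_2$. The automorphism $\beta$ is the identity on $\MM$ and sends $h_j$ to $-h_j$, so that $\beta\theta_t=\theta_{-t}\beta$. The $\MM$-bimodule $L^2\tilde\MM\ominus L^2\MM$ has the form $L^2\MM\otimes_{\A}\hk$, and so it is weakly contained in the coarse bimodule if $\A$ is injective. As usual, $\QQ\prec_{\MM}\NN$ means that $L^2\MM$ contains a non-zero $\QQ$-$\NN$ sub-bimodule which is finitely generated over $\NN$. The following is Theorem 3.1 in \cite{ipp}, in the form used in \cite{ioana}.

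\begin{lem}[\cite{ipp}]\label{lem:ipp}
Let $\QQ\subset\MM_1\ast_{\A}\MM_2$ be a von Neumann subalgebra. If $\inf_{u\in\U(\QQ)}\Re\,\tau(\theta_t(u)u^*)>0$ for some $t\in(0,1)$, then $\QQ\prec_{\MM}\MM_i$ for some $i$.
\end{lem}

The first part of the next lemma is due to Popa \cite{popao} (see Lemma 2.3 in \cite{kurosh}). The second part is the last step in the proof of Theorem 3.3 in \cite{kurosh}.

\begin{lem}[\cite{kurosh}\cite{popao}]\label{lem:nif}
Let $\MM=\MM_1\ast\MM_2$ be a free product of finite factors.
\begin{enumerate}
\item If $\QQ\subset\MM_1$ is diffuse and $u\in\U(\MM)$ satisfies $u^*\QQ u\subset\MM_i$, then $i=1$ and $u\in\MM_1$.
\item If $\QQ\subset\MM$ is a type $\mathrm{II}_1$ subfactor such that $\QQ'\cap\MM$ is a factor and $\QQ\prec_{\MM}\MM_i$, then $u^*\QQ u\subset\MM_i$ for some $u\in\U(\MM)$.
\end{enumerate}
\end{lem}

We close this section with the examples. The argument is the usual one for vanishing of $L^p$-cohomology under pinching (cf.\ Pansu \cite{pansu}).

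\begin{prop}\label{prp:pinch}
Let $\G$ be the fundamental group of a closed Riemannian $d$-manifold whose sectional curvature lies in $[-1,-a^2]$, where $a>0$. If $a(d-1)>p$, then $\G\in\TT_p$.
\end{prop}
\begin{proof}
The group $\G$ is torsion-free, non-elementary and hyperbolic. Let $b$ be a cocycle for a $p$-tempered representation $\pi$ on $\hh$. Let $X$ be the universal cover, with a base point $o$. Choose $0\le\p\in C_c^\infty(X)$ whose translates sum to $1$. The map $F(y)=\sum_g\p(g^{-1}y)b(g)$ is equivariant for the affine action on $\hh$ defined by $b$. For a unit vector $\eta\in\hh$, the function $f=\ip{F(\,\cdot\,),\eta}$ satisfies
\[
|\nabla f(y)|\le C\sum_{g:\,d(go,y)\le C}c_g,\quad\mbox{where }c_g=\sum_{s\in S}|\ip{\pi(g)b(s),\eta}|.
\]
Let $x$ range over a fixed compact set, let $v$ be a uniformly distributed unit tangent vector at $x$, and put $y=\exp_x(rv)$. Let $m_g$ be the probability that $d(go,y)\le C$. Then $\sum_gm_g=O(1)$, and $m_g=0$ outside a ball of radius $O(1+r)$. The upper curvature bound gives $m_g=O(e^{-hr})$ with $h=a(d-1)$. By H\"older's inequality and Lemma \ref{lem:rd}, the mean of $|\nabla f(y)|$ is at most $Q(r)e^{-hr/p}$ for a polynomial $Q$ independent of $\eta$.

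Let $F_r(x)$ be the mean of $F(y)$. This is again an equivariant map, and $\|\partial_rF_r(x)\|\le Q(r)e^{-hr/p}$. If $x$ moves with unit speed and $v$ is transported in parallel, then $y$ moves with speed at most $e^r$ by the lower curvature bound. Hence $\|\nabla F_r(x)\|\le Q(r)e^{(1-h/p)r}$. It follows that $F_r$ converges to a constant map as $r\to\infty$. Its value is a fixed point of the affine action, and so $b$ is a coboundary.
\end{proof}

Besides hyperbolic manifolds, this covers the sufficiently pinched manifolds of Gromov and Thurston \cite{gt}, which are not locally symmetric.

\section{Free Products}\label{sec:frp}
We first prove that tempered homomorphisms are locally rigid. The passage from almost invariant vectors to a harmonic cocycle in the proof is taken from Shalom \cite{shalom}.

\begin{prop}\label{prp:loc}
Let $\G\in\TT_2$ and $\e>0$. There is $\delta>0$ with the following property. If $\MM$ is a finite von Neumann algebra and $x,y\colon\G\to\U(\MM)$ are tempered homomorphisms with $\max_{s\in S}\|x(s)-y(s)\|_2<\delta$, then there exist a character $\chi$ of $\G$ and $u\in\U(\MM)$ such that $\|u-1\|_2<\e$ and
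\[
y(g)=\chi(g)\,ux(g)u^*\quad\mbox{for }g\in\G.
\]
\end{prop}
\begin{proof}
Suppose that $(\MM_n,x_n,y_n)$ is a counterexample for $\delta=1/n$. Let $\rho_n$ be the representation on $L^2\MM_n$ given by $\rho_n(g)a=y_n(g)ax_n(g)^*$, and let $\rho$ be the ultraproduct representation on $\hh=\prod_\omega L^2\MM_n$. The vector $1$ is $\rho$-invariant. We claim that $\rho$ is tempered on $\hh\ominus\C1$.

Let $\kappa_x$ and $\kappa_y$ be the ultraproducts of $\Ad x_n$ and $\Ad y_n$. Both are tempered on $\hh\ominus\C1$. Let $\hh_b\subset\hh$ be the closure of the set of sequences which are bounded in operator norm. This subspace is invariant, and $\rho=\kappa_x$ on it. So it remains to consider a vector $a=(a_n)$ which is orthogonal to $\hh_b$. Pairing $a_n$ with its polar part, we see that $\|a_n\|_1\to0$. Hence $|a|=(|a_n|)$ and $|a^*|=(|a_n^*|)$ are orthogonal to $1$. Lemma \ref{lem:cs} gives
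\[
|\ip{\rho(g)a,a}|^2\le\ip{\kappa_x(g)|a|,|a|}\,\ip{\kappa_y(g)|a^*|,|a^*|}.
\]
By Lemma \ref{lem:rd}, the sum of the right hand side over $B_R$ is at most $P(R)\|a\|^4$. Thus $a\in\hh^{(2)}$, and the claim follows.

Put $\Delta=\sum_{s\in S}(1-s)^*(1-s)=2\sum_{s\in S}(1-s)$. Choose a character $\chi_n$ for which the bottom $\mu_n$ of the spectrum of $(\chi_n\rho_n)(\Delta)$ is as small as possible. Testing with the trivial character and the vector $1$, we get $\mu_n\to0$. Hence $\rho$ contains the character $\lim\bar\chi_n$, which must be trivial by the claim. We replace $y_n$ by $\chi_ny_n$. This changes neither $\rho$ nor the conclusion to be proved, and now $\chi_n=1$.

By the claim, $\rho(\Delta)\geq c$ on $\hh\ominus\C1$ for some $c>0$. Therefore the spectral projection of $\rho_n(\Delta)$ for $[0,c/2]$ has rank one for $\omega$-almost every $n$. So $\mu_n$ is an eigenvalue, and there are unit eigenvectors $u_n$ with $\|u_n-1\|_2\to0$.

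Suppose that $\mu_n>0$ for $\omega$-almost every $n$. Then
\[
b(g)=\bigl(\mu_n^{-1/2}(\rho_n(g)u_n-u_n)\bigr)_n
\]
is a cocycle for $\rho$ such that $\sum_{s\in S}\|b(s)\|^2=1$ and $\sum_{s\in S}b(s)=0$. Since $\Re\ip{\rho_n(g)u_n-u_n,u_n}=O(\mu_n)$, we have $\ip{b(g),1}=i\p(g)$ for a homomorphism $\p\colon\G\to\R$. By the choice of $\chi_n$, the function $t\mapsto\ip{(e^{it\p}\rho_n)(\Delta)u_n,u_n}$ is minimal at $t=0$. Hence
\[
\sum_{s\in S}\p(s)\,\Im\ip{\rho_n(s)u_n,u_n}=0.
\]
Dividing by $\mu_n^{1/2}$ and passing to the limit, we obtain $\sum_s\p(s)^2=0$. Thus $b$ takes values in the tempered representation $\hh\ominus\C1$, and so $b(g)=\rho(g)\zeta-\zeta$ for some $\zeta$. But then $\sum_s\|b(s)\|^2=-2\sum_s\ip{b(s),\zeta}=0$, which is absurd.

Consequently, $y_n(g)u_n=u_nx_n(g)$ for all $g$ and $\omega$-almost every $n$. Since $|u_n|$ is $\Ad x_n$-invariant, it is equal to $1$. So $u_n$ is a unitary, and this contradicts the choice of $(\MM_n,x_n,y_n)$.
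\end{proof}

For a deformation which has a symmetry, the character can be removed.

\begin{lem}\label{lem:flow}
Let $\G\in\TT_2$ and let $L\G\subset\tilde\MM$ be a tempered inclusion. Let $(\theta_t)$ be a continuous one-parameter group of trace preserving automorphisms of $\tilde\MM$. Suppose that there is a trace preserving automorphism $\beta$ which fixes $L\G$ pointwise and satisfies $\beta\theta_t=\theta_{-t}\beta$. Then $\theta_t\to\mathrm{id}$ uniformly in $2$-norm on $\U(L\G)$ as $t\to0$.
\end{lem}
\begin{proof}
Let $\e>0$. The homomorphism $\theta_t|_\G$ is tempered. For small $t$, Proposition \ref{prp:loc} gives $\theta_t(g)=\chi(g)ugu^*$ with $\|u-1\|_2<\e$. Applying $\beta$, we get $\theta_{-t}(g)=\chi(g)\beta(u)g\beta(u)^*$. Hence $\theta_t=\Ad v\circ\theta_{-t}$ on $L\G$, where $v=u\beta(u)^*$. Therefore $\theta_{2t}=\Ad\theta_t(v)$ on $L\G$, and $\|\theta_t(v)-1\|_2<2\e$.
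\end{proof}

\begin{thm}\label{thm:frp}
Let $\MM=\MM_1\ast_{\A}\MM_2$ be a free product of finite von Neumann algebras amalgamated over an injective subalgebra. If $\G\in\TT_2$ and $L\G\subset\MM$ is a tempered inclusion, then $L\G\prec_{\MM}\MM_i$ for some $i$. If in addition $\A=\C$ and $\MM_1,\MM_2$ are factors, then $u^*(L\G)u\subset\MM_i$ for some $u\in\U(\MM)$.
\end{thm}
\begin{proof}
Let $\tilde\MM$, $\theta_t$ and $\beta$ be as in Section \ref{sec:pre}. Since $\A$ is injective, the inclusion $L\G\subset\tilde\MM$ is tempered. Lemmas \ref{lem:flow} and \ref{lem:ipp} give the first assertion. The second follows from Lemma \ref{lem:nif}, because $(L\G)'\cap\MM=\C$.
\end{proof}

We now obtain the analogue of the Kurosh isomorphism theorem. It involves no assumption on the position of the subfactors.

\begin{cor}\label{cor:kurosh}
Let $\MM_1,\ldots,\MM_n$ and $\NN_1,\ldots,\NN_m$ be factors of groups in $\TT_2$, and let each of $\MM_0$ and $\NN_0$ be either $\C$ or a free group factor. If
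\[
\MM=\MM_0\ast\MM_1\ast\cdots\ast\MM_n=\NN_0\ast\NN_1\ast\cdots\ast\NN_m,
\]
then $n=m$ and, after reordering, $\MM_i$ is unitarily conjugate to $\NN_i$ in $\MM$ for every $i\geq1$.
\end{cor}
\begin{proof}
A free group factor is a free product of finitely many copies of the hyperfinite factor $\RR$ by \cite{dyk} (and by \cite{openai} for infinite rank). We decompose $\MM_0$ and $\NN_0$ in this way. For $j\geq1$, the inclusion $\NN_j\subset\MM$ is tempered, since $\NN_j$ is a free component. Temperedness survives unitary conjugation and passage to an intermediate subalgebra. So we may apply Theorem \ref{thm:frp} repeatedly and conjugate $\NN_j$ into a single component on the left hand side. This component is not $\RR$, as $\NN_j$ is not injective. Thus $u_j^*\NN_ju_j\subset\MM_{\alpha(j)}$ for a unitary $u_j$ and an index $\alpha(j)\geq1$. In the same way, $v_i^*\MM_iv_i\subset\NN_{\gamma(i)}$ with $\gamma(i)\geq1$ for $i\geq1$.

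The unitary $w=u_jv_{\alpha(j)}$ satisfies
\[
w^*\NN_jw\subset v_{\alpha(j)}^*\MM_{\alpha(j)}v_{\alpha(j)}\subset\NN_{\gamma(\alpha(j))}.
\]
By Lemma \ref{lem:nif}, $\gamma(\alpha(j))=j$ and $w\in\NN_j$. So both inclusions are equalities. By symmetry, $\alpha$ and $\gamma$ are mutually inverse bijections.
\end{proof}

When $n\geq2$, this is a complete classification of these free products in terms of their components. Indeed, by \cite{dr} and \cite{openai}, the isomorphism class of $\MM$ does not depend on $\MM_0$.

Next we show that the cohomological condition can be read from the factor.

\begin{cor}\label{cor:inv}
Let $\G\in\TT_2$ and let $\Lambda$ be any countable group with $L\Lambda\cong L\G$. Then $H^1(\Lambda,\pi)=0$ for every tempered representation $\pi$ of $\Lambda$. In particular, among torsion-free hyperbolic groups, membership in $\TT_2$ depends only on the group factor.
\end{cor}
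\begin{proof}
Let $b$ be a cocycle for $\pi$. We use the Gaussian deformation as in \cite{ps}. Let $\Lambda\curvearrowright\Omega$ be the Gaussian action of the orthogonal representation underlying $\pi$, with Gaussian variables $W(\xi)$ of variance $\|\xi\|^2$. On $\tilde\MM=\Lambda\ltimes L^\infty\Omega$, let $\theta_t$ fix $L^\infty\Omega$ and send $h\in\Lambda$ to $e^{itW(b(h))}h$. Let $\beta$ fix $\Lambda$ and send $W(\xi)$ to $-W(\xi)$. The Koopman representation on $L^2\Omega\ominus\C1$ is tempered, and so $L^2\tilde\MM\ominus\ell_2\Lambda$ is weakly contained in the coarse $L\Lambda$-bimodule. Thus Lemma \ref{lem:flow} applies to $L\G=L\Lambda\subset\tilde\MM$. Since $\tau(\theta_t(h)h^{-1})=\exp(-t^2\|b(h)\|^2/2)$, the cocycle $b$ is bounded, and hence is a coboundary.
\end{proof}

The constant $\delta$ in Proposition \ref{prp:loc} does not depend on $\MM$, and this allows us to work in ultrapowers. For rigidity of property (T) factors in ultraproducts, see Peterson \cite{petu}.

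\begin{cor}\label{cor:ultra}
If $\G\in\TT_2$, then there is no tempered homomorphism from $\G$ into $\U((L\F_\infty)^\omega)$. In particular, $(L\G)^\omega\not\cong(L\F_\infty)^\omega$.
\end{cor}
\begin{proof}
Let $\NN=L\F_\infty$ and let $\tilde\NN=\NN\ast\NN\ast L\Z$, with $w$ the generator of $\Z$. Rotation of semicircular generators gives a continuous one-parameter automorphism group $(\alpha_t)$ of $\tilde\NN$ such that $\alpha_1$ takes the first copy of $\NN$ onto the second. Suppose that $x\colon\G\to\U(\NN^\omega)$ is tempered, and lift $x(s)$ to unitaries $x_n(s)$ in the first copy of $\NN$. The inclusion $\NN\subset\tilde\NN$ is a pointwise limit of isomorphisms. Hence there is an isomorphism $\NN^\omega\to\tilde\NN^\omega$ which agrees with the inclusion on $x(\G)$, and $x$ is tempered in $\tilde\NN^\omega$. Put
\[
d_n(t)=\inf_{\chi,u}\max_{s\in S}\|\alpha_t(x_n(s))-\chi(s)ux_n(s)u^*\|_2,
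\]
where $\chi$ runs over the characters of $\G$ and $u$ over $\U(\tilde\NN)$. The function $d_n$ is continuous and $d_n(0)=0$. For any sequence $(t_n)$, the automorphism $(\alpha_{t_n})_n$ of $\tilde\NN^\omega$ takes $x$ to a tempered homomorphism. By Proposition \ref{prp:loc}, $\lim d_n(t_n)$ therefore cannot lie in $(0,\delta)$. The intermediate value theorem forces $\lim d_n(1)=0$. So $\alpha_1(x(g))=\chi(g)ux(g)u^*$ for some character $\chi$ and some $u\in\U(\tilde\NN^\omega)$. Given $\chi$, the unitary $u$ is unique up to a scalar.

Let $\gamma$ be the automorphism of $\tilde\NN$ which is $\Ad w$ on the second copy of $\NN$ and fixes the first copy and $w$. Let $\sigma$ fix $\NN\ast\NN$ and send $w$ to $-w$. These automorphisms commute. By uniqueness, $\gamma(u)=cwu$ and $\sigma(u)=c'u$ for scalars $c,c'$ of modulus one. Then $\gamma\sigma(u)=cc'wu=-\sigma\gamma(u)$, a contradiction. The last assertion holds because $L\G\subset(L\G)^\omega$ is tempered.
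\end{proof}

\section{Increasing Unions}\label{sec:sub}
For an inclusion $\NN\subset\MM$, let $e$ be the Jones projection and let $\BB=\langle\MM,e\rangle$ be the basic construction, with its canonical trace $\Tr$. The $2$-norm on $\BB$ is taken with respect to $\Tr$. Following Christensen \cite{christensen}, we measure the distance from $\NN$ by means of the identity
\begin{equation}\label{eq:dist}
\|ueu^*-e\|_2=\sqrt2\,\|u-E_{\NN}(u)\|_2\quad\mbox{for }u\in\U(\MM).
\end{equation}
Given $L\G\subset\MM$ and $z\in L^2\BB$, we put
\[
D(z)=\max_{s\in S}\|szs^{-1}-z\|_2.
\]
Our aim is to find a $\G$-invariant projection near $e$ when $D(e)$ is small. We have no control of the whole representation on $L^2\BB$, so the proof of Proposition \ref{prp:loc} does not apply. We will control only the vectors which are supported, on one side, by a projection close to $e$. The reason this is possible is the following.

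\begin{lem}\label{lem:supp}
For every projection $q\in\BB$ there is a projection $\bar q\in\MM$ such that $q\le\bar q$ and $\tau(\bar q)\le\Tr(q)$.
\end{lem}
\begin{proof}
Since $e$ has central support $1$ and $e\BB e=\NN e$, we can write $q=\sum_iv_iv_i^*$, where $v_i^*v_i=p_ie$ for projections $p_i\in\NN$. Then $\Tr(q)=\sum_i\tau(p_i)$. Let $m_i\in L^2\MM$ be the image of the vector $1$ under $v_i$. Since $v_i$ commutes with the right action of $\NN$, its range is the closure of $m_i\NN$, and $m_i=m_ip_i$. The left support $\ell_i\in\MM$ of $m_i$ thus satisfies $v_iv_i^*\le\ell_i$ and $\tau(\ell_i)\le\tau(p_i)$. Take $\bar q=\bigvee_i\ell_i$.
\end{proof}

In the next lemma, $\G\in\TT_4$, the inclusions $L\G\subset\MM_n$ are tempered, and $\NN_n\subset\MM_n$ are von Neumann subalgebras with basic constructions $\BB_n=\langle\MM_n,e_n\rangle$. We are given projections $f_n\in\BB_n$, and we assume that
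\begin{equation}\label{eq:seq}
D(e_n)\to0\quad\mbox{and}\quad\|f_n-e_n\|_2\to0.
\end{equation}
Let $\rho$ be the conjugation representation of $\G$ on $\hh=\prod_\omega L^2\BB_n$. The vector $e=(e_n)=(f_n)$ is invariant, and hence is orthogonal to $\hh^{(4)}$. We put $\hk=\C e\oplus\hh^{(4)}$.

\begin{lem}\label{lem:side}
If $(\xi_n)$ is bounded in $2$-norm and $g\in\G$, then $(\xi_ngf_ng^{-1})_n$ and $(gf_ng^{-1}\xi_n)_n$ belong to $\hk$.
\end{lem}
\begin{proof}
The space $\hk$ is invariant under $\rho$ and under taking adjoints. So it is enough to consider $\xi=(\xi_n)$ with $\xi_n=\xi_nf_n$ and $\|\xi_n\|_2\le1$. Let $r_n\in L^2\MM_n$ be the modulus of $\xi_n$ for the left action of $\MM_n$, and put
\[
\xi^K=\bigl(1_{[0,K]}(r_n)\xi_n\bigr)_n .
\]
The increments of $K\mapsto\xi^K$ are orthogonal. Hence $\xi^K$ converges in $\hh$ to some $\xi^\infty$ as $K\to\infty$.

We first show that $\xi-\xi^\infty\in\hh^{(4)}$. The modulus of the $n$-th term of $\zeta=\xi-\xi^K$ is $r'_n=r_n1_{(K,\infty)}(r_n)$, and $\tau(r'_n)\le1/K$. The modulus of its conjugate by $g$ is $gr'_ng^{-1}$. With $r_n^0=r'_n-\tau(r'_n)$, Lemma \ref{lem:cs} gives
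\[
|\ip{\rho(g)\zeta,\zeta}|^2\le\lim\ip{gr_n^0g^{-1},r_n^0}+K^{-2}.
\]
Since $L\G\subset\MM_n$ is tempered, Lemma \ref{lem:rd} yields
\[
\sum_{g\in B_R}|\ip{\rho(g)\zeta,\zeta}|^4\le2P(R)+2|B_R|K^{-4}.
\]
Letting $K\to\infty$ with $R$ fixed, we get the bound $2P(R)$ for $\xi-\xi^\infty$, as required.

It remains to show that $\xi^K\in\hk$. Changing notation, we assume that $r_n\le K$. For a projection $q\in\BB_n$, the left support of $\xi_nq$ has trace at most $\Tr(q)$. By Lemma \ref{lem:supp}, it lies under a projection $\bar q\in\MM_n$ with $\tau(\bar q)\le\Tr(q)$. Therefore
\[
\|\xi_nq\|_2\le\|\bar q\xi_n\|_2\le K\Tr(q)^{1/2}.
\]
We apply this to the spectral projection $q_n$ of $f_n(1-e_n)f_n$ for $(\e,1]$, where $\e>0$. Since $\Tr(q_n)\le\|f_n-e_n\|_2^2/\e\to0$, we obtain
\[
\lim\|\xi_n(1-e_n)\|_2\le\lim\|\xi_nq_n\|_2+\lim\|(f_n-q_n)(1-e_n)\|\le\sqrt\e.
\]
Thus $\xi=(\xi_ne_n)$. Under the identification of $(L^2\BB_n)e_n$ with $L^2\MM_n$, we have $\xi_ne_n=a_ne_n$ with $a_na_n^*\le r_n^2\le K^2$. So $a_n\in\MM_n$ and $\|a_n\|\le K$. It follows from \eqref{eq:seq} that $\rho(g)\xi=(ga_ng^{-1}e_n)_n$. Hence the diagonal coefficient of $\xi-(\lim\tau(a_n))e$ is a coefficient of the ultraproduct of the tempered representations $L^2\MM_n\ominus\C1$. By Lemma \ref{lem:rd}, this vector is in $\hh^{(2)}\subset\hh^{(4)}$.
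\end{proof}

\begin{prop}\label{prp:half}
Let $\G\in\TT_4$. There are $\delta>0$ and $C\geq1$ with the following property. Let $L\G\subset\MM$ be a tempered inclusion and let $\NN\subset\MM$ be a von Neumann subalgebra with $D(e)\le\delta$. Then for every projection $f\in\BB$ with $\|f-e\|_2\le\delta$, there is a projection $f'\in\BB$ such that
\[
\|f'-f\|_2\le CD(f)\quad\mbox{and}\quad D(f')\le D(f)/2.
\]
\end{prop}
\begin{proof}
Suppose that $(\MM_n,\NN_n,f_n)$ is a counterexample for $\delta=1/n$ and $C=n$. Then \eqref{eq:seq} holds, and $\e_n=D(f_n)$ is positive and tends to $0$. Write $f_{n,g}=gf_ng^{-1}$. The formula
\[
b(g)=\bigl(\e_n^{-1}(f_{n,g}-f_n)\bigr)_n
\]
defines a cocycle for $\rho$. For any projections $q,q'$, one has
\[
q-q'=(q-q')q+q'(q-q')\quad\mbox{and}\quad(q-q')^2=(q-q')q-(q-q')q'.
\]
By the first identity and Lemma \ref{lem:side}, $b(g)\in\hk$. Since $\ip{f_{n,g}-f_n,f_n}=O(\e_n^2)$, we have in fact $b(g)\in\hh^{(4)}$. As $\G\in\TT_4$, there is $\zeta\in\hh^{(4)}$ such that $b(g)=\rho(g)\zeta-\zeta$.

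The representation on $\hh^{(4)}$ has no almost invariant vectors. So there is a constant $A$ such that $\|\eta\|\le A\max_s\|\rho(s)\eta-\eta\|$ for $\eta\in\hh^{(4)}$. Also, given $\e>0$, there is a finitely supported probability measure $\mu$ on $\G$ with $\|\rho(\mu)\zeta\|\le\e$. Put $h_n=\sum_g\mu(g)f_{n,g}$. Then $0\le h_n\le1$ and $\|h_n-f_n\|_2=O(\e_n)$. Moreover,
\[
\bigl(\e_n^{-1}(sh_ns^{-1}-h_n)\bigr)_n=\sum_g\mu(g)(b(sg)-b(g))=(\rho(s)-1)\rho(\mu)\zeta,
\]
so that $\lim D(h_n)/\e_n\le2\e$.

We have to replace $h_n$ by a projection. We have
\[
h_n-h_n^2=\frac12\sum_{g,g'}\mu(g)\mu(g')(f_{n,g}-f_{n,g'})^2.
\]
By the second identity above and Lemma \ref{lem:side}, the vector $\eta=(\e_n^{-1}(h_n-h_n^2))_n$ belongs to $\hk$. It is orthogonal to $e$, because $h_n-h_n^2$ is positive and has trace $O(\e_n^2)$. Hence $\eta\in\hh^{(4)}$. Since $D(h_n-h_n^2)\le3D(h_n)$, it follows that $\|\eta\|\le6A\e$. The projection $f_n'=1_{[1/2,1]}(h_n)$ satisfies $\|f'_n-h_n\|_2\le2\|h_n-h_n^2\|_2$. Therefore
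\[
\|f'_n-f_n\|_2=O(\e_n)\quad\mbox{and}\quad\lim D(f'_n)/\e_n\le(2+24A)\e.
\]
For small $\e$, this contradicts the choice of $f_n$.
\end{proof}

The following is the main result of this section.

\begin{thm}\label{thm:sub}
Let $\G\in\TT_4$. There is a constant $C$ such that the following holds for every tempered inclusion $L\G\subset\MM$, and in particular for $\MM=L\G$. For every von Neumann subalgebra $\NN\subset\MM$, there is a projection $f\in(L\G)'\cap\langle\MM,e\rangle$ with $\|f-e\|_2\le CD(e)$. Consequently,
\[
\sup_{u\in\U(L\G)}\|u-E_{\NN}(u)\|_2\le2C\max_{s\in S}\|s-E_{\NN}(s)\|_2.
\]
\end{thm}
\begin{proof}
Let $\delta\le1$ and $C_0$ be the constants of Proposition \ref{prp:half}, and put $C=2C_0/\delta$. If $CD(e)\geq1$, we take $f=0$. Otherwise, we start with $f_0=e$ and apply the proposition repeatedly. We obtain projections $f_k$ such that
\[
D(f_k)\le2^{-k}D(e)\quad\mbox{and}\quad\|f_{k+1}-f_k\|_2\le2^{-k}C_0D(e).
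\]
The process never stops, since $\|f_k-e\|_2\le2C_0D(e)\le\delta$. The limit $f$ is a projection which commutes with $\G$, and hence with $L\G$. For $u\in\U(L\G)$, we have $\|ueu^*-e\|_2\le2\|f-e\|_2$. Now use \eqref{eq:dist}.
\end{proof}

\begin{cor}\label{cor:union}
Let $\G\in\TT_4$ and let $\NN_1\subset\NN_2\subset\cdots$ be subfactors which generate $\MM=L\G$. For all large $k$, there are projections $q_k\in\NN_k'\cap\MM$ such that $q_k\MM q_k=\NN_kq_k$ and $\tau(q_k)\to1$. In particular, if the subfactors are irreducible, then $\NN_k=\MM$ for large $k$.
\end{cor}
\begin{proof}
Let $e_k$ be the Jones projection of $\NN_k$, so that $D(e_k)\to0$. Theorem \ref{thm:sub} gives projections $f_k\in\MM'\cap\langle\MM,e_k\rangle$ with $\|f_k-e_k\|_2\to0$. We have $f_k=Jq_kJ$ for a projection $q_k\in\NN_k'\cap\MM$, where $J$ is the canonical conjugation on $L^2\MM$. Then $\Tr(e_kf_k)=\tau(q_k)$, and hence $\tau(q_k)\to1$. On the other hand, $\Tr(f_k)\to1$ and
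\[
\Tr(f_k)=\dim_{\NN_k}\bigl((L^2\MM)q_k\bigr)=[q_k\MM q_k:\NN_kq_k]/\tau(q_k).
\]
So the index is eventually less than $2$, and is then equal to $1$ by \cite{jones}.
\end{proof}

\begin{cor}\label{cor:fg}
Let $\G\in\TT_4$. Every countable group $\Lambda$ with $L\Lambda\cong L\G$ is finitely generated.
\end{cor}
\begin{proof}
By Theorem \ref{thm:sub}, there is a finitely generated subgroup $\Lambda_0\le\Lambda$ such that $\|h-E_{L\Lambda_0}(h)\|_2<1$ for every $h\in\Lambda$. This means that $\Lambda_0=\Lambda$.
\end{proof}

\begin{rem}
By Proposition \ref{prp:pinch}, the results of Section \ref{sec:frp} apply to closed hyperbolic manifolds of dimension at least $4$, and those of Section \ref{sec:sub} apply in dimension at least $6$. The exponent $4$ enters only through the one-sided estimate in Lemma \ref{lem:side}. We do not know whether Theorem \ref{thm:sub} holds for all groups in $\TT_2$.

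The method says nothing in dimension $3$, where zero belongs to the spectrum of the Laplacian on $1$-forms of the universal cover. Also, we need the inclusion in Theorem \ref{thm:frp} to be tempered. Thus, for $\G\in\TT_2$, we have shown that $L\G$ is not a free component of a free group factor, but we have not ruled out an arbitrary embedding of $L\G$ into one.
\end{rem}

\begin{thebibliography}{99}
\bibitem{chh} I. Chifan and C. Houdayer, \emph{Bass--Serre rigidity results in von Neumann algebras}, Duke Math. J. \textbf{153} (2010).
\bibitem{christensen} E. Christensen, \emph{Subalgebras of a finite algebra}, Math. Ann. \textbf{243} (1979).
\bibitem{cj} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. \textbf{17} (1985).
\bibitem{cowling} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).
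\bibitem{dyk} K. Dykema, \emph{Free products of hyperfinite von Neumann algebras and free dimension}, Duke Math. J. \textbf{69} (1993).
\bibitem{dr} K. Dykema and F. R\u{a}dulescu, \emph{Rescalings of free products of $\mathrm{II}_1$-factors}, Proc. Amer. Math. Soc. \textbf{131} (2003).
\bibitem{gtd} D. Gaboriau and R. Tucker-Drob, \emph{Approximations of standard equivalence relations and Bernoulli percolation at $p_u$}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016).
\bibitem{gt} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987).
\bibitem{harpe} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris \textbf{307} (1988).
\bibitem{hu} C. Houdayer and Y. Ueda, \emph{Rigidity of free product von Neumann algebras}, Compos. Math. \textbf{152} (2016).
\bibitem{ioana} A. Ioana, \emph{Cartan subalgebras of amalgamated free product $\mathrm{II}_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).
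\bibitem{ipp} A. Ioana, J. Peterson and S. Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. \textbf{200} (2008).
\bibitem{jolissaint} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990).
\bibitem{jones} V. Jones, \emph{Index for subfactors}, Invent. Math. \textbf{72} (1983).
\bibitem{openai} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026.
\bibitem{solid} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004).
\bibitem{kurosh} N. Ozawa, \emph{A Kurosh type theorem for type $\mathrm{II}_1$ factors}, arXiv:math/0401121.
\bibitem{pansu} P. Pansu, \emph{Cohomologie $L^p$ et pincement}, Comment. Math. Helv. \textbf{83} (2008).
\bibitem{peterson} J. Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. \textbf{175} (2009).
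\bibitem{petu} J. Peterson, \emph{On ultraproduct approximations and property (T) factors}, arXiv:2605.16669.
\bibitem{ps} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems \textbf{32} (2012).
\bibitem{popao} S. Popa, \emph{Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory \textbf{9} (1983).
\bibitem{corr} S. Popa, \emph{Correspondences}, INCREST preprint, 1986.
\bibitem{shalom} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).
\bibitem{shl} D. Shlyakhtenko, \emph{Vanishing of the first $L^2$-Betti number and $W^*$-equivalence}, arXiv:2612.45955.
\bibitem{weil} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964).
\end{thebibliography}
\end{document}
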